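\documentclass[12pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\numberwithin{equation}{section}
\calclayout

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}

\theoremstyle{definition}
\newtheorem{rema}[prop]{Remark}

\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bG}{\mathbb G}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\rH}{\mathrm H}
\newcommand{\rR}{\mathrm R}
\newcommand{\sA}{\mathsf A}
\newcommand{\sE}{\mathsf E}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Gr}{\operatorname{Gr}}
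\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\tw}[2]{{}^{#1}\!#2}

\title[Norm one groups in degree five]{Stable rationality of norm one groups in degree five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the group $\SL_1(D)$ of a central division algebra of degree five is stably rational, over any field. The proof uses the adjoint variety of $\sE_8$, and the result extends to all central simple algebras of index dividing $30$.
\end{abstract}

\maketitle

\section{Introduction}
\label{sect:intro}

Let $A$ be a central simple algebra over a field $k$ and
$$
\SL_1(A)=\{\Nrd=1\}\subset A
$$
the algebraic group of elements of reduced norm one. It is a form of $\SL_n$, and its stable birational type depends only on the Brauer class of $A$. A classical problem in the birational geometry of algebraic groups, see \cite{Vos}, is to decide when this variety is
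\begin{itemize}
\item retract rational, or
\item stably rational.
\end{itemize}
The first property is governed by the reduced Whitehead group $\mathrm{SK}_1$. It holds when the index of $A$ is squarefree, by \cite{Wang} and \cite[Th\'eor\`eme 5.9]{Gil09}. Suslin conjectured that it fails otherwise; see \cite{Mer} for indices divisible by $4$, and the recent preprint \cite{SK} for the general case.

The second property is less understood. For squarefree index, the essential case is that of a division algebra $D$ of prime degree $p$. When $p=2$ or $3$, the group $\SL_1(D)$ is rational. This is an instance of a general fact about groups of rank $\le 2$: the variety of maximal tori is rational, and so is the generic torus. For $p\ge 5$ the generic torus is {\em not} stably rational \cite{LB}, and the argument breaks down. To our knowledge, stable rationality of $\SL_1(D)$ has been open for every prime $p\ge 5$, even for cyclic algebras.

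We settle the case $p=5$:

\begin{theo}
\label{thm:main}
Let $k$ be a field and $D$ a central simple $k$-algebra of degree $5$. Then
\begin{itemize}
\item the variety $\SL_1(D)\times \bA^{57}$ is rational over $k$,
\item for $\lambda\in k^\times$, the hypersurface $\{\Nrd=\lambda\}\subset D$ is stably birational to a projective homogeneous variety of type $\sE_8$,
\item the stable birational type of this hypersurface depends only on the subgroup of $\rH^3(k,\bQ/\bZ(2))$ generated by $(\lambda)\cup[D]$.
\end{itemize}
Moreover, $\SL_1(A)$ is stably rational for every central simple $k$-algebra $A$ of index dividing $30$.
\end{theo}

This is proved in Section~\ref{sect:stable}, where we also give applications to finite group actions and to character varieties. We do not know whether $\SL_1(D)$ itself is rational.

The link between algebras of degree $5$ and $\sE_8$, via a subgroup of type $\sA_4+\sA_4$, is well known in Galois cohomology \cite{Che}, \cite{Gar}. It has been used to compare algebraic cycles on the hypersurfaces $\{\Nrd=\lambda\}$ and on flag varieties of $\sE_8$, modulo $5$ \cite{Fin}. Such comparisons ignore field extensions of degree prime to $5$, to which stable rationality is sensitive. The new ingredient here is a birational description of the quotient of the adjoint variety $X$ of $\sE_8$ by the center $\mu_5$ of that subgroup: it parametrizes $5\times 5$ matrices with a line in $\bP^4$ attached to each eigenvalue, together with some scaling data (Theorem~\ref{thm:quotient}). After twisting by $D$, both $X$ and $X/\mu_5$ are rational, and we compare the two fibrations of $(\SL_1(D)\times X)/\mu_5$.

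Two other problems in degree $5$ were solved recently: division algebras are cyclic \cite{BV}, and the generic one has rational center \cite{Bel}. The proof of Theorem~\ref{thm:main} uses neither result.

\section{Reduced norms}
\label{sect:norms}

\subsection*{Notation}
The field $k$ is arbitrary. We write $X\sim Y$ for birationality over the ground field, and $\bP(U)$ for the space of lines in a vector space $U$. Torsors and their cohomology sets are taken in the fppf topology; we pass between left and right torsors by inversion. If a group $G$ acts on $X$ and $\tau$ is a $G$-torsor, then $\tw{\tau}{X}$ is the twist of $X$. A $G$-equivariant morphism $\tau\to X$ yields a rational point on $\tw{\tau}{X}$.

\subsection*{Torsors}
Let $A$ be a central simple algebra over a field $K$. For $\lambda\in K^\times$, put
$$
N(A,\lambda):=\{\Nrd=\lambda\}\subset A.
$$
We will use the following results.

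\begin{itemize}
\item[({\bf A})]
The map $\lambda\mapsto N(A,\lambda)$ identifies $K^\times/\Nrd(A^\times)$ with $\rH^1(K,\SL_1(A))$. The group $\Nrd(A^\times)$ is generated by the norms from finite extensions of $K$ which split $A$ \cite[Sections 2.6, 2.7]{GS}. In particular, an $\SL_1(A)$-torsor is trivial if it becomes trivial over an extension of degree prime to $\deg(A)$.
\item[({\bf B})]
An absolutely simple simply connected $K$-group $G$ has a Rost invariant
$$
r_G\colon \rH^1(K,G)\to \rH^3(K,\bQ/\bZ(2)),
$$
which vanishes on the trivial torsor. For a homomorphism $\iota\colon S\to G$ of such groups, $r_G\circ\iota_*=n_\iota r_S$, where $n_\iota$ is the Dynkin index \cite[Part II, Sections 7, 9]{GMS}. If $G$ is simply laced and, over $\bar k$, the group $S$ is the subgroup attached to a root subsystem, then $n_\iota=1$.
\item[({\bf C})]
Let $A$ have prime degree $p$. The Rost invariant of $N(A,\lambda)$ generates the same subgroup as $(\lambda)\cup[A]$ \cite[Part II, Section 11]{GMS}, \cite{GQ}. It vanishes if and only if $\lambda\in\Nrd(A^\times)$. This is due to Merkurjev and Suslin \cite[Theorem 12.2]{MS}, and to Gille in characteristic $p$ \cite[Th\'eor\`eme 6]{Gil00}.
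\item[({\bf D})]
Every $K$-group of type $\sE_7$ splits over an extension of $K$ whose degree has no prime factors other than $2$ and $3$ \cite{Tits}.
\end{itemize}

\subsection*{Primary decomposition}
The reduction to prime power degrees is formal, and probably known; we include the argument.

\begin{prop}
\label{prop:primary}
Let $A$ be Brauer equivalent to $D_1\otimes\cdots\otimes D_r$, where the $D_i$ are central division $k$-algebras of pairwise coprime degrees $n_i$. Then $\SL_1(A)$ is stably birational to $\prod_i\SL_1(D_i)$.
\end{prop}

\begin{proof}
Put $n=\prod_i n_i$. For every extension $K/k$, we have
\begin{equation}
\label{eqn:norms}
\Nrd(A_K^\times)=\bigcap_i \Nrd(D_{i,K}^\times).
\end{equation}
Indeed, a field that splits $A$ splits each $D_i$, which gives one inclusion, by ({\bf A}). A field that splits $D_i$ has an extension of degree dividing $n/n_i$ that splits $A$. Thus, for $\lambda$ in the right side, all $\lambda^{n/n_i}$ are in the left side, and so is $\lambda$.

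Consider the group
$$
Q:=\{(g_i)\mid \Nrd(g_1)=\cdots=\Nrd(g_r)\}\subset\prod_i\GL_1(D_i).
$$
It surjects onto the rational variety $\prod_i\PGL_1(D_i)$. The kernel is the subgroup $s_1^{n_1}=\cdots=s_r^{n_r}$ of $\bG_m^r$, which is isomorphic to $\bG_m$, as the $n_i$ are pairwise coprime. By Hilbert's Theorem 90, $Q$ is rational.

The fiber product $\GL_1(A)\times_{\bG_m}Q$, formed with respect to reduced norms, is a torsor over $Q$ under $\SL_1(A)$, and a torsor over $\GL_1(A)$ under $\prod_i\SL_1(D_i)$. By \eqref{eqn:norms}, both are trivial at the generic point. Hence
$$
\SL_1(A)\times Q\sim \GL_1(A)\times\prod_i\SL_1(D_i),
$$
and the claim follows.
\end{proof}

\section{The adjoint variety: geometry}
\label{sect:adjoint}

In this section and the next, all groups are split.

\subsection*{Roots}
Let $W$ and $V$ be $5$-dimensional vector spaces, with bases $w_i$ and $v_i$ indexed by $i\in\bZ/5$. Let $e_i$ and $f_i$ be the corresponding weights of $\SL(W)$ and $\SL(V)$, so that
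$$
\sum_i e_i=\sum_i f_i=0,\qquad (e_i,e_j)=(f_i,f_j)=\delta_{ij}-\tfrac15,\qquad (e_i,f_j)=0.
$$
For $I\subseteq\bZ/5$, put $e_I=\sum_{i\in I}e_i$ and $f_I=\sum_{i\in I}f_i$. The root system $\sE_8$ consists of the $40$ vectors $e_i-e_j$, $f_i-f_j$, with $i\ne j$, and the $200$ vectors
$$
e_I+f_J,\qquad 1\le |I|\le 4,\qquad |J|\equiv 2|I| \pmod 5.
$$
Accordingly, the split group $G$ of type $\sE_8$ contains
$$
H:=(\SL(W)\times\SL(V))/\{(\zeta^{-2},\zeta)\mid \zeta\in\mu_5\}.
$$
Both factors embed into $H$, and the center $\mu\simeq\mu_5$ of $H$ coincides with the center of $\SL(V)$. The action of $\mu$ defines a $\bZ/5$-grading of the Lie algebra of $G$:
$$
\fg=\fg_0\oplus\cdots\oplus\fg_4,\qquad \fg_0=\mathrm{Lie}(H),\qquad \fg_1=W\otimes\wedge^2V.
$$
The root $e_I+f_J$ occurs in $\fg_{|I|}$.

We denote by $u_\alpha$ and $h_\alpha$ the root vectors and coroots of a Chevalley basis. There is a $G$-invariant symmetric bilinear form on $\fg$, defined over $\bZ$, with
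$$
(u_\alpha,u_{-\alpha})=1,\qquad (h_\alpha,h_\beta)=(\alpha,\beta).
$$
It is nondegenerate in every characteristic, since the lattice $\sE_8$ is unimodular. We obtain two $H$-equivariant linear maps
$$
y\colon \fg\to\fsl(W)^*=\End(W)/k,\qquad a\colon\fg\to\fg_1.
$$
Here, $y(x)$ is the restriction of the linear form $(x,\cdot)$ to $\fsl(W)$, the identification is by the trace pairing, and $a$ is the projection.

\subsection*{Equations}
The {\em adjoint variety}
$$
X\subset\bP(\fg)
$$
is the $G$-orbit of the points $[u_\alpha]$. It is the variety of parabolic subgroups with Levi factor of semisimple type $\sE_7$; it is smooth and projective over $\bZ$, and
$$
\dim X=57.
$$
Let $\hat X\subset\fg$ be the affine cone over $X$.

The weights of the diagonal torus $T_W\subset\SL(W)$ on $\fg$ are the $e_i-e_j$, $i\neq j$, each of multiplicity one, and the $e_I$, for nonempty $I\subseteq\bZ/5$. These are pairwise distinct, and $I=\bZ/5$ gives the weight zero. The class $y(x)$ is diagonal if and only if $x$ has no components of weights $e_i-e_j$. In this case, we write
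\begin{equation}
\label{eqn:components}
x=\sum_{\emptyset\ne I\subseteq\bZ/5}x_I,
\end{equation}
with $x_I$ of weight $e_I$. Note that $a(x)=\sum_i x_{\{i\}}$, with $x_{\{i\}}\in w_i\otimes\wedge^2V$.

\begin{lemm}
\label{lemm:recursion}
Let $R$ be a $k$-algebra and $x\in\hat X(R)$. Assume that $y(x)$ is the class of a diagonal matrix, with entries $t_i\in R$. Then, for all $I\subseteq\bZ/5$ and all distinct $i,j\in I$,
\begin{equation}
\label{eqn:recursion}
(t_i-t_j)\,x_I=\sum_{\substack{I=I'\sqcup I''\\ j\in I',\ i\in I''}}[x_{I'},x_{I''}].
\end{equation}
\end{lemm}

\begin{proof}
Let $h$ be the coroot of $e_i-e_j$. We start in characteristic zero, with an arbitrary $x\in\hat X$. There is the standard identity
$$
[x,[z,x]]=2(x,z)\,x,\qquad z\in\fg;
$$
it is immediate for $x=u_\alpha$ and $z$ in the Chevalley basis, and follows in general by equivariance. Let $x=\sum_\beta x_\beta$ be the decomposition into $T_W$-weight vectors. Taking $z=h$ and extracting the component of a weight $\gamma$, we find
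$$
\sum_{\alpha+\beta=\gamma}\beta(h)\,[x_\alpha,x_\beta]=2(x,h)\,x_\gamma.
$$
Assume that the integer $\gamma(h)$ is zero. Then $\alpha(h)=-\beta(h)$, and the pairs $(\alpha,\beta)$ and $(\beta,\alpha)$ contribute equally. Therefore,
\begin{equation}
\label{eqn:half}
\sum_{\alpha+\beta=\gamma,\ \beta(h)>0}\beta(h)\,[x_\alpha,x_\beta]=(x,h)\,x_\gamma.
\end{equation}
These quadratic equations have integer coefficients. As $X$ is flat over $\bZ$, they hold on $\hat X$ over every field.

We apply \eqref{eqn:half} to the given point $x$ and to $\gamma=e_I$. We have $(x,h)=t_i-t_j$. By \eqref{eqn:components}, only weights $\alpha=e_{I'}$ and $\beta=e_{I''}$ contribute. The conditions $\beta(h)>0>\alpha(h)$ mean that
$$
i\in I''\setminus I',\qquad j\in I'\setminus I'',
$$
and then $\beta(h)=1$. The equality $e_{I'}+e_{I''}=e_I$ means that the combination of characteristic functions $1_{I'}+1_{I''}-1_I$ is constant. It vanishes at $i$, so that $I=I'\sqcup I''$.
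\end{proof}

\subsection*{The moment map}

\begin{lemm}
\label{lemm:dominant}
The map $a$ does not vanish identically on $\hat X$, and the map $y\colon\hat X\to\fsl(W)^*$ is dominant.
\end{lemm}

\begin{proof}
We may assume that $k=\bar k$. We first produce an $x\in\hat X$ with
\begin{equation}
\label{eqn:independent}
a(x)=\sum_i w_i\otimes a_i,\qquad a_i\in\wedge^2V \text{ linearly independent}.
\end{equation}
Let $d$ be the homomorphism from the lattice spanned by the $e_i$ and $f_i$ to $\bZ/5$ given by $d(e_i)=d(f_i)=i$. Let $\fm\subset\fg$ be the span of the $u_\alpha$ with $d(\alpha)=1$. It is preserved by the connected group $G'\subset G$ generated by the root subgroups with $d(\alpha)=0$. If two roots satisfy
$$
d(\alpha)=d(\beta)=1,\qquad (\alpha,\beta)=1,
$$
then $\alpha-\beta$ is a root in the kernel of $d$, whose reflection exchanges $\alpha$ and $\beta$. Thus $[u_\alpha]$ and $[u_\beta]$ are in the same $G'$-orbit.

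For each $i\in\bZ/5$, choose $r\ne s$ with $r+s=1-i$, and consider the roots
$$
\alpha_i=e_i-e_{i-1},\qquad \beta_i=e_i+f_r+f_s,\qquad \gamma_i=e_i+e_{i+2}-f_{2i+1}.
$$
The value of $d$ on each of these is $1$, and
$$
(\alpha_i,\beta_i)=(\alpha_i,\gamma_i)=(\alpha_{i+2},\gamma_i)=1.
$$
It follows that the five points $[u_{\beta_i}]$ are in a single $G'$-orbit, which is an irreducible subvariety of $X\cap\bP(\fm)$. At a general point $[x]$ of this orbit, all five coordinates along the $u_{\beta_i}$ are nonzero. Then $a_i$ is a nonzero combination of the $v_r\wedge v_s$ with $r+s=1-i$, which gives \eqref{eqn:independent}.

The tangent space to $\hat X$ at the smooth point $x$ contains $[\fg,x]$. If $b\in\fsl(W)$ annihilates its image under $y$, then
$$
0=([z,x],b)=(z,[x,b]),\quad\text{for all } z\in\fg.
$$
Hence $[b,x]=0$. Projecting to $\fg_1$, we get $\sum_i b(w_i)\otimes a_i=0$, so that $b=0$. Thus the differential of $y|_{\hat X}$ is surjective at $x$.
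\end{proof}

\section{The adjoint variety modulo $\mu_5$}
\label{sect:quotient}

\subsection*{Five lines}
Let $C\subset\wedge^2V$ be the $7$-dimensional cone of decomposable bivectors, including $0$.

\begin{lemm}
\label{lemm:lines}
Let $k=\bar k$, and let $x\in\hat X$ be such that $y(x)$ is diagonal. Then $x_{\{i\}}\in w_i\otimes C$, for all $i$.
\end{lemm}

\begin{proof}
We may assume that $x_{\{i\}}\neq 0$. Consider the one-parameter subgroup of $T_W$ with weight $4$ on $w_i$ and weight $-1$ on the other $w_j$. Its weight on $x_I$ is $5-|I|$, if $i\in I$, and $-|I|$, otherwise. The maximum is attained only for $I=\{i\}$. Passing to the limit in \eqref{eqn:components}, we see that $[x_{\{i\}}]\in X$.

A bivector outside $C$ has rank $4$. If $x_{\{i\}}\notin w_i\otimes C$, then some $\SL(V)$-translate of it is a combination, with nonzero coefficients, of $u_\alpha$ and $u_\beta$, where
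$$
\alpha=e_i+f_1+f_2,\qquad \beta=e_i+f_3+f_4.
$$
Acting by the maximal torus of $G$, we find that $X$ contains the line joining $[u_\alpha]$ and $[u_\beta]$. Then $\beta-\alpha$ is a weight of the tangent space to $X$ at $[u_\alpha]$. All such weights are roots, whereas $(\alpha,\beta)=0$ shows that $\beta-\alpha$ has square length $4$. This is a contradiction.
\end{proof}

Let
$$
B\subset\bP(\End(W)/k)=\bP^{23}
$$
be the open set of classes of endomorphisms with distinct eigenvalues. A geometric point of $B$ determines a decomposition of $W$ into eigenlines $W_i$, and thus a decomposition $\fg_1=\bigoplus_i W_i\otimes\wedge^2V$. Let
$$
Z\subset B\times\bP(\fg_1)
$$
be the variety of pairs in which the vector in $\fg_1$ has all five components in $W_i\otimes C$. \'Etale locally on $B$, it is the product of $B$ with the projectivization of the cone $C^5$. Hence $Z$ is geometrically integral, and
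$$
\dim Z=23+(5\cdot 7-1)=57=\dim X.
$$
The group $H$ acts on $Z$, and $\mu$ acts trivially. By Lemmas~\ref{lemm:dominant} and \ref{lemm:lines}, there is an $H$-equivariant rational map
$$
\pi\colon X\dashrightarrow Z,\qquad [x]\mapsto([y(x)],[a(x)]).
$$

\subsection*{Reconstruction}

\begin{theo}
\label{thm:quotient}
The map $\pi$ is dominant and is generically a $\mu$-torsor. In particular, $X/\mu\sim Z$.
\end{theo}

\begin{proof}
Put $F=k(X)$, and let $F_0\subset F$ be the function field of the closure of the image of $\pi$. Choose linear forms $m$ on $\End(W)/k$ and $\ell$ on $\fg_1$ such that $m\circ y$ and $\ell\circ a$ do not vanish identically on $\hat X$. Represent the generic point of $X$ by the vector $x\in\hat X(F)$ with $m(y(x))=1$, and put
$$
\kappa:=\ell(a(x))\in F^\times.
$$
Then $y(x)$ and $\kappa^{-1}a(x)$ have coordinates in $F_0$.

Let $\Omega$ be a separable closure of $F_0$ and $R=F\otimes_{F_0}\Omega$. Since $[y(x)]\in B(F_0)$, there is a $g\in\SL(W)(\Omega)$ such that, for $x':=gx\in\hat X(R)$, the class $y(x')$ is diagonal, with pairwise distinct entries $t_i\in\Omega$. The components $x'_{\{i\}}$ are in $\kappa\,\fg_\Omega$. By \eqref{eqn:recursion} and induction on $|I|$,
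\begin{equation}
\label{eqn:powers}
x'_I\in\kappa^{|I|}\fg_\Omega,\quad\text{for all nonempty } I\subseteq\bZ/5.
\end{equation}
This includes the component of weight zero. Pairing with the coroot $h$ of $e_1-e_2$, we obtain
$$
0\ne t_1-t_2=(x',h)=(x'_{\bZ/5},h)\in\kappa^5\,\Omega,
$$
so that $\kappa^5\in\Omega$. By \eqref{eqn:powers}, the coordinates of $x'$, and thus those of $x$, are in the subalgebra $\Omega[\kappa]\subset R$, of dimension $\le5$ over $\Omega$. It follows that the coordinates of $x$ generate an $F_0$-subalgebra of $F$ of dimension $\le5$. This subalgebra is a field, hence equals $F$:
$$
[F:F_0]\le5.
$$
Since $\dim X=\dim Z$, the map $\pi$ is dominant, and $F_0=k(Z)$.

The action of $\mu$ gives a $\bZ/5$-grading of $F$, in which $F_0$ has degree zero and $\kappa$ is homogeneous of nonzero degree. Thus $1,\kappa,\ldots,\kappa^4$ are linearly independent over $F_0$. They form a basis of $F$, and $\kappa^5\in F_0^\times$. This says that $\mathrm{Spec}(F)$ is a $\mu$-torsor over $F_0$.
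\end{proof}

\section{Twisted forms}
\label{sect:twists}

Let $D$ be a central division algebra of degree $5$ over $k$; in particular, $k$ is infinite. Let $D'$ be the division algebra of degree $5$ with
$$
[D']=3[D],\quad\text{equivalently,}\quad [D]=2[D'],
$$
in $\Br(k)$.

\subsection*{Lifting to $H$}
Consider the central extension
$$
1\to\mu\to H\to\PGL(W)\times\PGL(V)\to1.
$$
With $\mu$ identified with the center of $\SL(V)$, the center $\mu_5\times\mu_5$ of $\SL(W)\times\SL(V)$ maps to $\mu$ by $(\zeta_1,\zeta_2)\mapsto\zeta_1^3\zeta_2$. The obstruction to lifting the torsor defined by $(D',D)$ to $H$ is therefore
$$
3[D']+[D]=10[D]=0\quad\text{in}\quad \rH^2(k,\mu)\subset\Br(k).
$$
Let $\tau$ be a lift. Then $\tw{\tau}{\End(W)}=D'$, the group $\tw{\tau}{G}$ is of type $\sE_8$, and it contains
$$
S:=\tw{\tau}{\SL(V)}=\SL_1(D),
$$
with center $\mu$. In particular, $S$ acts on $\tw{\tau}{X}$.

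The conclusion of Theorem~\ref{thm:quotient} can be checked over a separable closure of $k$, where $\tau$ is trivial, so it holds for the twist of $\pi$. Thus there are dense open subsets $X^\circ\subset\tw{\tau}{X}$ and $Z^\circ\subset\tw{\tau}{Z}$, the first one $\mu$-stable, such that
\begin{equation}
\label{eqn:torsor}
\pi\colon X^\circ\to Z^\circ
\end{equation}
is a $\mu$-torsor.

\subsection*{Rationality}

\begin{prop}
\label{prop:Z}
For every lift $\tau$, the variety $\tw{\tau}{Z}$ is rational.
\end{prop}

\begin{proof}
It is fibered over $\tw{\tau}{B}$, an open subset of the projective space $\bP(D'/k)$. Let $K$ be the function field of this space. It suffices to show that the generic fiber is rational over $K$.

Represent the generic point by an element $\theta$ of the division algebra $D'_K$. Then $E=K(\theta)$ is a separable maximal subfield. It splits $D'$, hence also $D$.

The multiplication map $\End(W)\otimes\fg_1\to\fg_1$ is $H$-equivariant, so that
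$$
M:=\tw{\tau}{\fg_1}\otimes_kK
$$
is a $D'_K$-module, with a commuting action of $S_K$. In particular, it is a $10$-dimensional $E$-vector space, on which $S_E$ acts. Extending scalars along the five $K$-embeddings of $E$ into a separable closure of $K$, we obtain the five eigenspaces $W_i\otimes\wedge^2V$ of $\theta$. The cones $W_i\otimes C$ descend to a cone $C'\subset M$, defined over $E$, and the generic fiber is the projectivization, over $K$, of the Weil restriction $\rR_{E/K}(C')$.

The base of the cone $C'$ is a projective homogeneous variety under $S_E$, and a form of $\Gr(2,V)$. Since $S_E$ is split, it is $\Gr(2,5)$. Hence a dense open subset of $C'$ is isomorphic to $\bA^6\times\bG_m$, with scalars acting on the second factor. The generic fiber is thus birational to
$$
\rR_{E/K}(\bA^6)\times\bigl(\rR_{E/K}(\bG_m)/\bG_m\bigr),
$$
which is open in $\bA^{30}\times\bP^4$.
\end{proof}

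\begin{prop}
\label{prop:X}
There is a lift $\tau$ such that $\tw{\tau}{X}$ has a $k$-point. For such $\tau$, the variety $\tw{\tau}{X}$ is rational.
\end{prop}

\begin{proof}
Start with any lift. By Proposition~\ref{prop:Z}, there is a point $z\in Z^\circ(k)$. Since $\mu$ is central in $H$, we can multiply $\tau$ by an arbitrary $\mu$-torsor $\eta$. This gives another lift, leaves $\tw{\tau}{Z}$ unchanged, and twists \eqref{eqn:torsor} by $\eta$. For a suitable $\eta$, the fiber over $z$ becomes trivial, which gives a $k$-point.

A projective homogeneous variety with a $k$-point is rational: the unipotent radical of an opposite parabolic subgroup is an affine space, and embeds as an open subset \cite[Theorem 21.20]{Bor}.
\end{proof}

For the rest of the paper, we fix $\tau$ as in Proposition~\ref{prop:X}.

\subsection*{Triviality of torsors}

\begin{lemm}
\label{lemm:trivial}
Let $K/k$ be a field extension and $\xi$ an $S$-torsor over $K$. If there is an $S$-equivariant morphism $\xi\to(\tw{\tau}{X})_K$, then $\xi$ is trivial.
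\end{lemm}

\begin{proof}
Put $G_1=(\tw{\tau}{G})_K$ and $X_1=(\tw{\tau}{X})_K$. Both $X_1$ and $\tw{\xi}{X_1}$ have $K$-points. Hence each of the groups $G_1$ and $\tw{\xi}{G_1}$ has a parabolic $K$-subgroup whose Levi factor has derived group of type $\sE_7$. The connected center of this Levi factor is a split torus of rank one, so the ambient group splits as soon as the derived group does. Applying ({\bf D}) twice, we find an extension $L/K$, of degree prime to $5$, over which both $G_1$ and $\tw{\xi}{G_1}$ are split, and in particular isomorphic.

A group of type $\sE_8$ is its own automorphism group. Therefore, the image of $\xi_L$ in $\rH^1(L,G_1)$ is trivial. By ({\bf B}), we have $r_S(\xi_L)=0$. By ({\bf C}), the torsor $\xi_L$ is trivial, and by ({\bf A}), so is $\xi$.
\end{proof}

\section{Stable birational geometry}
\label{sect:stable}

\subsection*{Two fibrations}

\begin{prop}
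\label{prop:double}
In the notation of Section~\ref{sect:twists}, the varieties
$$
\SL_1(D)\times\tw{\tau}{Z}\quad\text{and}\quad\PGL_1(D)\times\tw{\tau}{X}
$$
have $S$-stable dense open subsets which are $S$-equivariantly isomorphic. Here, $S$ acts on the two groups by left translations, trivially on $\tw{\tau}{Z}$, and through $\tw{\tau}{G}$ on $\tw{\tau}{X}$.
\end{prop}

\begin{proof}
Let
$$
P:=(S\times X^\circ)/\mu,\qquad \zeta\cdot(g,x)=(g\zeta^{-1},\zeta x),
$$
with $S$ acting by left translations on the first factor. The map $(g,x)\mapsto(g\mu,gx)$ induces an $S$-equivariant isomorphism
$$
(S\times\tw{\tau}{X})/\mu\stackrel{\sim}{\longrightarrow}(S/\mu)\times\tw{\tau}{X}.
$$
It identifies $P$ with a dense open subset of $\PGL_1(D)\times\tw{\tau}{X}$.

The second fibration is
$$
P\to Z^\circ,\qquad (g,x)\mapsto\pi(x).
$$
This is the $S$-torsor induced from \eqref{eqn:torsor}. Its generic fiber maps equivariantly to $\tw{\tau}{X}$, via $(g,x)\mapsto gx$, and is trivial, by Lemma~\ref{lemm:trivial}. After shrinking $Z^\circ$, we have $P\simeq S\times Z^\circ$.
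\end{proof}

\subsection*{Norm one groups and their torsors}
The following statement contains Theorem~\ref{thm:main}.

\begin{theo}
\label{thm:precise}
Let $k$ be a field, let $D,D_1,D_2$ be central simple $k$-algebras of degree $5$, and let $\lambda,\lambda_1,\lambda_2\in k^\times$.
\begin{enumerate}
\item We have $\SL_1(D)\times\bA^{57}\sim\bA^{81}$.
\item There is a group of type $\sE_8$ over $k$ whose adjoint variety $X_\lambda$ satisfies
$$
N(D,\lambda)\times\bA^{57}\sim X_\lambda\times\bA^{24}.
$$
\item If $(\lambda_1)\cup[D_1]$ and $(\lambda_2)\cup[D_2]$ generate the same subgroup of $\rH^3(k,\bQ/\bZ(2))$, then
$$
N(D_1,\lambda_1)\times\bA^{81}\sim N(D_2,\lambda_2)\times\bA^{81}.
$$
\item If $A$ is a central simple $k$-algebra of index dividing $30$, then $\SL_1(A)$ is stably rational.
\end{enumerate}
\end{theo}

\begin{proof}
If $D$ is split, then $N(D,\lambda)\simeq\SL_5$ is rational, and (1) and (2) hold, with $X_\lambda=X$. Otherwise, $D$ is a division algebra, and (1) follows from Proposition~\ref{prop:double}: the varieties $\tw{\tau}{Z}$ and $\tw{\tau}{X}$ are rational of dimension $57$, by Propositions~\ref{prop:Z} and \ref{prop:X}, and $\PGL_1(D)$ is open in $\bP(D)=\bP^{24}$.

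\medskip

For (2), we twist the isomorphism of Proposition~\ref{prop:double} by the $S$-torsor $\xi=N(D,\lambda)$. This gives
$$
\xi\times\tw{\tau}{Z}\sim(\xi/\mu)\times X_\lambda,
$$
where $X_\lambda$ is the twist of $\tw{\tau}{X}$ by $\xi$. The projection to $\bP(D)$ identifies $\xi/\mu$ with $\PGL_1(D)$.

\medskip

For (3), put $N_i=N(D_i,\lambda_i)$. By ({\bf C}), each of these varieties has a point over the function field of the other. Over that field, it is isomorphic to $\SL_1(D_i)$, and (1) applies. Hence
$$
N_1\times\bA^{81}\sim N_1\times N_2\times\bA^{57}\sim N_2\times\bA^{81}.
$$

\medskip

For (4), Proposition~\ref{prop:primary} and (1) reduce us to the known case of a division algebra $A$ of degree $2$ or $3$. We recall an argument. In degree $2$, the group $\SL_1(A)$ is a quadric. In degree $3$, the substitution $g=1+u^{-1}$ shows that it is birational to the quadric $\Nrd(1+u)-\Nrd(u)=0$. Since $\SL_1(A)$ is unirational and $k$ is infinite, these quadrics have smooth $k$-points, and are rational.
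\end{proof}

\begin{rema}
The proof of Lemma~\ref{lemm:trivial} uses that $5$ is a torsion prime of $\sE_8$ but not of $\sE_7$. No exceptional group has a torsion prime $p\ge7$, and the problem remains open in these degrees.
\end{rema}

\subsection*{Conjugation actions}
We now take $k=\bC$. We use the No-Name Lemma: over a variety with a generically free action of a linear algebraic group, an equivariant vector bundle is equivariantly birational to a product with an affine space with trivial action \cite[Section 3.2]{CTS}.

By \cite{LPR}, the group $\SL_5$ is not stably Cayley. In particular, it is not $\PGL_5$-equivariantly birational to its Lie algebra, even after multiplying both by an affine space with trivial action. For finite subgroups, we obtain:

\begin{coro}
\label{coro:finite}
Let $\Gamma\subset\PGL_5(\bC)$ be a finite group. Its action on $\SL_5$ by conjugation is stably linearizable: for some $m$, the variety $\SL_5\times\bA^m$, with $\Gamma$ acting trivially on $\bA^m$, is $\Gamma$-birational to a linear representation.
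\end{coro}

\begin{proof}
Let $U$ be a faithful representation of $\Gamma$. The twist of $\SL_5$ by the Galois extension $\bC(U)/\bC(U)^\Gamma$ is $\SL_1(D)$, for an algebra $D$ of degree $5$ over $\bC(U)^\Gamma$. Theorem~\ref{thm:precise}(1) yields a $\Gamma$-equivariant birational map
$$
\SL_5\times\bA^{57}\times U\dashrightarrow\bA^{81}\times U.
$$
By the No-Name Lemma, the source is $\Gamma$-birational to $\SL_5\times\bA^{57+\dim U}$.
\end{proof}

\begin{coro}
\label{coro:character}
For $r\ge2$, the $\SL_5$-character variety $(\SL_5)^r/\!\!/\PGL_5$ of the free group of rank $r$ is stably rational over $\bC$.
\end{coro}

\begin{proof}
The action of $\PGL_5$ on $(\SL_5)^r$ is generically free, with closed general orbits. Let $U$ be the space of pairs of $5\times5$ matrices, and consider the rational quotient of $(\SL_5)^r\times U$ by $\PGL_5$. By the No-Name Lemma, it is stably birational to the character variety. It is also fibered over $U/\PGL_5$, which is stably rational \cite{BL}. The generic fiber is $\SL_1(D)^r$, where $D$ is the generic division algebra of degree $5$, and this is stably rational, by Theorem~\ref{thm:precise}(1).
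\end{proof}

\end{document}
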